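\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,tikz}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{main}{Theorem}\renewcommand{\themain}{\Alph{main}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\orb}{\mathcal{O}}
\newcommand{\wt}{\widetilde}
\newcommand{\cat}{\textsc{CAT}}
\newcommand{\heis}{\textsc{Heis}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[An exotic aspherical projective surface]{An aspherical projective
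surface that is not covered by euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  The universal cover of a closed aspherical manifold need not be
  homeomorphic to euclidean space (Davis), but the standard
  constructions of such manifolds do not produce complex structures.
  In this article we construct a smooth complex projective surface
  whose universal cover is contractible and is not simply connected at
  infinity.  It is an abelian branched cover of a blown-up compact ball
  quotient, and its branch locus contains a long knotted chain of
  complex lines.  The surface has ample canonical bundle, so it is also
  an aspherical Einstein $4$-manifold that is not covered by $\R^4$.
\end{abstract}
\maketitle

\section*{Introduction}

A manifold is \emph{aspherical} when its universal cover is
contractible.  In 1983 Davis used reflection groups to build closed
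aspherical manifolds, in every dimension at least $4$, whose universal
covers are not simply connected at infinity and hence are not euclidean
spaces \cite{Da83}.  Davis and Januszkiewicz obtained more examples by
hyperbolization \cite{DaJa91}.  These methods are poorly suited to
complex geometry.  Right-angled reflection groups, for example, act
geometrically on $\cat(0)$ cube complexes, and a K\"ahler group with
such an action is virtually a product of surface groups and a free
abelian group \cite{DePy19}.  The familiar aspherical projective
manifolds, such as abelian varieties, locally symmetric varieties,
Kodaira fibrations and the branched covers of Mostow-Siu and
Stover-Toledo \cite{MoSi80,StTo22}, are all covered by euclidean space.
As far as we know, it has remained open whether this is true of every
aspherical projective manifold, or even of every aspherical compact
complex manifold.  We show that it is not.

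\begin{main}[Exotic universal cover]\label{main:exotic}
  There is a smooth complex projective surface $Y$ whose universal
  cover is contractible but is not simply connected at infinity.  In
  particular, $Y$ is aspherical and its universal cover is not
  homeomorphic to $\R^4$.
\end{main}

The construction has a global part and a local part.  A finite
arrangement of complex lines in the unit ball $B \subset \C^2$
determines an orbifold, obtained by blowing up the triple points and
giving each line order $5$.  The global part places the arrangement
inside a very large compact ball quotient and takes a branched cover.
If the orbifold and certain smaller ones are aspherical, then so is the
resulting surface.  The local part is based on a configuration of five
lines that we call a \emph{joint}.  A joint identifies a figure-eight
loop around one pair of lines with a figure-eight loop around another
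pair, and it does so without creating any $2$-spheres.  A chain of
joints carries this loop along an arc in $\partial B$ of our choosing.
When the arc is suitably knotted, the homotopy type of the orbifold is
unchanged but the knot can be detected at infinity.

The surface also has the metric and analytic properties one expects
from its relation to a ball quotient.

\begin{main}[Einstein metric]\label{main:einstein}
  The surface $Y$ is Kobayashi hyperbolic and it has a
  K\"ahler-Einstein metric of negative Ricci curvature.  Nevertheless,
  no closed manifold homotopy equivalent to $Y$ is covered by $\R^4$ or
  has a locally $\cat(0)$ metric.
\end{main}

Surfaces are the natural place to look for such examples.  Liu, Maxim
and Wang conjecture that aspherical projective manifolds have Stein
universal covers \cite{LiMaWa21}, and a contractible Stein manifold of
complex dimension other than $2$ is diffeomorphic to euclidean space.

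Many of our tools are borrowed.  Abelian covers of blown-up line
arrangements go back to Hirzebruch \cite{Hi83}, and the covers we need
exist because of a theorem of Stover and Toledo \cite{StTo22}.  The use
of congruence conditions to control totally geodesic hypersurfaces
follows Millson \cite{Mi76} and Bergeron, Haglund and Wise
\cite{BeHaWi11}.  Our cone metrics adapt the cusp closings of Hummel and
Schroeder \cite{HuSc96} and the fillings of Fujiwara and Manning
\cite{FuMa10}.  Detecting the end by geodesic retraction onto a link is
an idea of Davis and Januszkiewicz \cite{DaJa91}, and splicing knot
exteriors into the boundary of a contractible $4$-manifold goes back to
Gordon \cite{Go75}.  Knotted strings of round balls appear in
\cite{GrLaTh88}.  For another recent use of orbifold structures along
totally geodesic divisors, see \cite{HuWu26}.  The main new ingredient
is the joint.

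The first four sections contain the general machinery: a criterion for
an end to be non-simply connected, the orbifolds of line arrangements,
their cone metrics, and the passage from an arrangement to a surface.
The next three sections build the particular arrangement we use, and the
final section proves the main theorems.

\section{Ends of open $4$-manifolds\label{sec:ends}}

This section gives a test, in terms of linking numbers, which shows that
a $4$-manifold is not $\R^4$.  Recall that a non-compact manifold $N$ is
\emph{simply connected at infinity} when every compact set $K$ lies in a
compact set $K'$ such that all loops in $N \setminus K'$ are
null-homotopic in $N \setminus K$.

\begin{defn}[Splice pairs]
  Let $W$ be a contractible smooth oriented $4$-manifold with boundary,
  not necessarily compact.  Disjoint $1$-cycles in $\partial W$ bound
  $2$-chains in $W$, and their \emph{linking number} $\lk$ is the
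  intersection number of these chains.  A \emph{splice pair} in
  $\partial W$ consists of a submanifold $E$ diffeomorphic to the
  exterior of a non-trivial knot and a compact oriented surface $S$ of
  genus one with one boundary component, subject to two conditions.
  First, $S \cap E = \partial S$ is an essential curve in the torus
  $\partial E$.  Second, the Seifert form $(a,b) \mapsto \lk(a^+,b)$ on
  $H_1(S;\Q)$ is non-degenerate.  Here $a^\pm$ denote the two push-offs
  of $a$ from $S$.
\end{defn}

The torus of a splice pair stays essential once a large compact set is
removed from the interior of $W$.

\begin{lem}[An essential torus]\label{lem:torus}
  If $(E,S)$ is a splice pair in $\partial W$, then there is a compact
  set $K$ in the interior of $W$ such that $\pi_1(\partial E) \to
  \pi_1(W \setminus K)$ is injective.
\end{lem}

\begin{proof}
  Fix a collar $\partial W \times [0,1]$ and let $W_1$ be the
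  contractible manifold $W \setminus (\partial W \times [0,1))$.  Let $A
  = E \cup S$ and let $c$ and $\nu$ be a standard pair of generating
  curves of $S$.  Choose a compact connected polyhedron $K_0 \subset
  W_1$ that contains $A \times \{1\}$ and in which $c \times \{1\}$ and
  $\nu \times \{1\}$ bound.  Then choose a larger one $K \subset W_1$
  such that $H_1(K_0) \to H_1(K)$ is zero.  Let $U_0$ and $U$ be the
  complements in $W$ of $K_0 \cup (A \times [0,1])$ and of $K \cup (A
  \times [0,1])$.

  Linking with $c$ and $\nu$ defines classes $u,v \in H^1(U_0;\Z)$.  By
  duality,
  \[ H^2(U_0) \cong H^3(W,U_0) \cong H_1(K_0,A \times \{1\}), \]
  which is a quotient of $H_1(K_0)$.  The same holds for $U$, so the
  restriction $H^2(U_0) \to H^2(U)$ is zero and $u \cup v = 0$ on $U$.
  Replace $U$ by its component containing the push-offs of $S$ and
  $\partial E$.  The vanishing of the cup product means that $(u,v)
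  \colon \pi_1(U) \to \Z^2$ lifts to the integral Heisenberg group.  We
  view the lift $\psi$ as a map to the rational Heisenberg group
  $\heis$.

  Composing $\psi$ with the two push-offs gives maps $\psi^\pm \colon
  \pi_1(S) \to \heis$.  Their abelianizations are the Seifert matrix and
  its transpose, which are invertible over $\Q$.  Thus each of them
  sends $c$ and $\nu$ to a free basis of $\heis$ as a rational $2$-step
  nilpotent group, and there is an automorphism $\phi$ of $\heis$ with
  $\phi \circ \psi^+ = \psi^-$.  By van Kampen's theorem $\psi$ extends
  across $S \times [0,1)$ to a map into $\Lambda = \heis \rtimes_\phi
  \Z$.  The curve $\partial S$ is sent to a non-trivial element of
  $\heis$, and a curve in $\partial E$ crossing $\partial S$ once is
  sent to an element that generates $\Lambda/\heis$.  Hence
  $\pi_1(\partial E)$ injects into $\Lambda$.  It also injects into
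  $\pi_1(E)$ because the knot is non-trivial.  Adding $E \times [0,1)$
  we obtain a map from $\pi_1(W \setminus K)$ to the amalgam $\Lambda
  *_{\Z^2} \pi_1(E)$ that is injective on $\pi_1(\partial E)$.
\end{proof}

A retraction carries this torus out to infinity.

\begin{prop}[End criterion]\label{prop:end}
  Let $N$ be a smooth oriented $4$-manifold without boundary that
  contains $W$ as a smooth submanifold and a closed subset.  If
  $\partial W$ contains a splice pair and $N \setminus
  \operatorname{int} W$ retracts onto $\partial W$, then $N$ is not
  simply connected at infinity.
\end{prop}

\begin{proof}
  We may assume that the retraction $\varrho$ is smooth, is a collar
  projection near $\partial W$, and is transverse to the torus $T =
  \partial E$.  Extending by the identity gives a map $N \setminus K \to
  W \setminus K$, where $K$ is the set constructed in
  Lemma~\ref{lem:torus}.  The preimage $\varrho^{-1}(T)$ is an oriented
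  $3$-manifold with boundary $T$ and it is closed in $N$.  Given a
  compact set $K' \supset K$, this $3$-manifold contains a closed
  oriented surface that misses $K'$ and is homologous to $T$.  Some
  component of this surface maps to $T$ with non-zero degree, so it
  contains a loop whose image in $\pi_1(T)$ is non-trivial.  By
  Lemma~\ref{lem:torus} the loop is essential in $N \setminus K$.
\end{proof}

\section{Line arrangements and their orbifolds\label{sec:orbifolds}}

In this section we fix our conventions for arrangements.  We write $B$
for the open unit ball in $\C^2$ and $\sph^3$ for its boundary.  A
\emph{line} is always an affine complex line.

\begin{defn}[Arrangements]
  An \emph{arrangement} $\A$ is a finite set of lines meeting $B$ such
  that no two meet on $\sph^3$ and at most three pass through any point
  of $B$.  Its \emph{vertices} are its double and triple points in $B$.
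  To form the orbifold $\orb(\A)$ we blow up the triple points in $\bar
  B$ and give the strict transform of each line order $5$.  The
  exceptional curves have order $1$.  We use the same construction with
  $\bar B$ replaced by an open convex subset of $\C^2$.  Homotopy
  notions for an orbifold refer to its classifying space.
\end{defn}

A small neighborhood of a double point has the homotopy type of
$K((\Z/5)^2,1)$.  A small neighborhood of a triple point retracts onto
the exceptional curve, which is a sphere with three cone points of order
$5$.  This orbifold is hyperbolic, and in its fundamental group the
product of the three meridians is trivial.

\begin{defn}[Markings and colorings]
  A \emph{marking} of $\A$ is a set of lines, called \emph{outer} lines,
  with exactly one through each triple point.  A subset $\cS \subset \A$
  is \emph{closed} when it contains the outer line through a triple
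  point whenever it contains the other two.  A \emph{coloring} assigns
  to each line $\ell$ a non-zero vector $\chi(\ell) \in (\Z/5)^3$, so
  that any two lines meeting in $B$ have independent colors and the
  three colors at a triple point sum to zero.
\end{defn}

Sending each meridian to its color defines a homomorphism on
$\pi_1\orb(\A)$ that is injective on local groups.  The universal cover
of the orbifold of a colored arrangement is therefore a manifold.  The
next lemma lets us change the convex domain freely.

\begin{lem}[Convex domains]\label{lem:convex}
  Let $\Omega \subset \Omega'$ be open convex sets that meet the same
  lines and contain the same vertices.  Then the inclusion is a homotopy
  equivalence, both of the orbifolds and of the complements of the
  lines.
\end{lem}

\begin{proof}
  Choose a compact convex set $C \subset \Omega$ whose interior contains
  the vertices and meets each of these lines.  For $z \in \Omega'$
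  outside the interior of $C$ pick a point $c_z \in C$, lying on the
  line through $z$ if there is one.  On a neighborhood of $z$ meeting no
  other line, use the vector field $z' \mapsto c_z - z'$.  Combine these
  fields with a partition of unity and multiply by a non-negative
  function that vanishes exactly on $C$.  The forward flow fixes $C$,
  preserves each line and both domains, and decreases the distance to
  $C$.  It lifts to the blow-up and it carries every compact subset of
  $\Omega'$ into $\Omega$.
\end{proof}

\section{Cone metrics\label{sec:cones}}

This section shows that a large ball around an arrangement can be
replaced by a cone without losing non-positive curvature.  We give $B$
the complex hyperbolic metric of holomorphic curvature $-4$.  In
horospherical coordinates it is $dt^2 + e^{2t} g_H + e^{4t}\theta^2$,
where $g_H = dx^2+dy^2$ and $\theta$ is the invariant contact form on
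the Heisenberg group with $d\theta = 2\,dx \wedge dy$.

\begin{lem}[Model metric]\label{lem:model}
  Let $f$ be a smooth convex function on $(0,\infty)$ with $f(t) = t$
  for $t \leq 1$ and $f(t) = e^t$ for $t \geq 2$.  For all small $\mu >
  0$ there is a smooth positive function $h$, equal to $\mu f$ for $t
  \leq 3$ and to $e^{2t}$ for large $t$, such that $dt^2 + f^2 g_H +
  h^2\theta^2$ has negative sectional curvature where $t \geq 2$.
\end{lem}

\begin{proof}
  Assume $t \geq 2$ and put $b = h'/h$ and $\tau = h/f^2$.  Use an
  orthonormal frame with $e_0 = \partial_t$, with $e_1$ and $e_2$
  horizontal, and with $e_3$ vertical.  By the Gauss and Codazzi
  equations (compare \cite{Be12,HuSc96}), the negative of the curvature
  operator splits into three blocks.  Up to fixed signs off the diagonal
  they are
  \[ \begin{pmatrix} b'+b^2 & 2\tau(b-1) \\ 2\tau(b-1) & 1+3\tau^2
     \end{pmatrix}
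     \quad \text{and two copies of} \quad
     \begin{pmatrix} 1 & \tau(b-1) \\ \tau(b-1) & b-\tau^2
     \end{pmatrix}, \]
  acting on the pairs $(e_0 \wedge e_3, e_1 \wedge e_2)$, $(e_0 \wedge
  e_1, e_2 \wedge e_3)$ and $(e_0 \wedge e_2, e_3 \wedge e_1)$.  On
  $[3,4]$ let $b$ increase from $1$ to $2$.  Since $\tau'/\tau = b-2$,
  we have $\tau \leq \mu$ on $[2,4]$, and the blocks are positive
  definite there when $\mu$ is small.

  Now consider the curvature tensors with $b=2$, $b'=0$ and $0 \leq \tau
  \leq 1$.  The blocks are positive definite for $\tau < 1$, and $\tau =
  1$ gives the complex hyperbolic tensor.  This is a compact family of
  tensors with negative sectional curvature.  For $t \geq 4$ we can
  therefore let $\log \tau$ increase to $0$, with its first two
  derivatives so small that the sectional curvature stays negative.
\end{proof}

We also need the standard result on branched covers \cite[4.4]{Gr87},
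\cite[Theorem~2.1]{Al00}.

\begin{fact}[Branched covers]\label{fact:branched}
  A cyclic cover of a complete $\cat(0)$ space, branched along a closed
  convex subset and given the induced length metric, is $\cat(0)$.
\end{fact}

The model can now be transplanted to a large sphere in $B$.

\begin{prop}[Coning off]\label{prop:cone}
  For every arrangement $\A$ there is a compact ball $U \subset B$,
  containing the vertices in its interior and with $(U,\A)$
  diffeomorphic to $(\bar B,\A)$, and there is a Riemannian metric on $B
  \setminus \operatorname{int} U$ with the following properties.
  \begin{enumerate}
  \item It is the complex hyperbolic metric outside a compact set.
  \item It extends smoothly by the euclidean cone of radius $1$ over
    $\partial U$.  Away from the apex the result has non-positive
    curvature and the lines, extended conically, are totally geodesic.
  \item Every cover of $\partial U$ that is branched with order $5$ at
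    all points over the lines, and nowhere else, is $\cat(1)$.
  \end{enumerate}
\end{prop}

\begin{proof}
  Let $d$ be the distance from the origin $o$ and let $\sigma_\ell$ be
  the holomorphic isometric involution fixing $\ell \in \A$.  Seen from
  a point of $\ell$ that tends to infinity, $o$ and $\sigma_\ell(o)$ are
  equally far away and converge to the same ideal point.  Hence $d \circ
  \sigma_\ell - d$ tends to zero at infinity, with all derivatives, on
  the unit neighborhood of $\ell$.  These neighborhoods are disjoint
  outside a compact set.  By averaging and using cutoff functions we get
  a function $\hat d$ such that $\hat d - d$ tends to zero with all
  derivatives and, far from $o$, $\hat d$ is $\sigma_\ell$-invariant
  near each $\ell$.

  For large $R$ put $t = \hat d - R$, $L = \{t=0\}$ and $U = \{t \leq
  1\}$.  The convex combinations of $d$ and $\hat d$ have no critical
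  points far from $o$, either on $B$ or on the lines, so $(U,\A)$ is
  diffeomorphic to $(\bar B,\A)$.  Write the metric of $L$ as $g_H +
  \theta^2$, where $\theta$ is the unit form vanishing on the complex
  tangents.  Use the gradient lines of $t$ to identify $\{t \geq 0\}$
  with $L \times [0,\infty)$.  Choose $t_0$ so that $h = e^{2t}$ for $t
  \geq t_0$.  We use the metric $dt^2 + f^2 g_H + h^2\theta^2$ for $0 <
  t \leq t_0$, and on $[t_0,t_0+1]$ we blend it into the original metric
  with a cutoff function of $t$.  Near $\ell$ the construction is
  $\sigma_\ell$-invariant, so $\ell$ is totally geodesic.

  As $R \to \infty$ the function $t$, seen from any point of $L$,
  converges smoothly on compact sets to a Busemann function.  Thus the
  new metric converges to the model, uniformly for $2 \leq t \leq
  t_0+1$, and it has negative curvature there when $R$ is large.  For $t
  \leq 3$ it is the warped product $dt^2 + f^2 g_L$ with $g_L = g_H +
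  \mu^2\theta^2$.  When $\mu$ is small and then $R$ is large, the balls
  of radius $100$ in $(L,g_L)$ are as close as we like to euclidean
  balls, and each meets the lines in at most one geodesic segment.  In
  particular $g_L$ has curvature at most $1$.  Since $f'' \geq 0$ and
  $f' \geq 1$, the warped product has non-positive curvature.  This
  proves (1) and (2).

  The metric on $\partial U$ is $g_L$, and its closed balls of radius at
  most $20$ are convex and $\cat(1)$.  Apply Fact~\ref{fact:branched} to
  the euclidean cones over them.  By Berestovskii's theorem
  \cite[II.3.14]{BrHa99}, the components of their preimages in the
  branched cover are $\cat(1)$.  Every triangle of perimeter less than
  $2\pi$ lies deep inside such a component, which proves (3).
\end{proof}

\section{From arrangements to surfaces\label{sec:surfaces}}

In this section we turn a suitable arrangement into an aspherical
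projective surface.  The arrangement must first be arithmetic.

\begin{defn}[Rational arrangements]
  Let $k = \Q(\sqrt2,i)$, let $\mathfrak{o}$ be its ring of integers,
  and consider the hermitian form
  \[ (z,z) = |z_1|^2 + |z_2|^2 - \sqrt2\,|z_3|^2. \]
  It is positive definite at the other archimedean place, so it is
  anisotropic over $k$.  The map $[z] \mapsto 2^{-1/4}(z_1/z_3,z_2/z_3)$
  identifies its negative directions with $B$.  Points and lines defined
  over $k$ are \emph{rational}, and the rational points are dense.  For
  an integer $q \geq 3$, the principal congruence subgroup $\Gamma(q)$
  of the unitary group of $\mathfrak{o}^3$ acts freely and cocompactly
  on $B$.
\end{defn}

The following is the case of \cite[Theorem~1.2]{StTo22} that we need.
That theorem says that the corresponding central extension by $\Z/5$ is
residually finite, so it splits over a subgroup of finite index.

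\begin{fact}[Stover-Toledo]\label{fact:st}
  If $D$ is a totally geodesic divisor in $\Gamma(q) \backslash B$, then
  its class in $H^2(\,\cdot\,;\Z/5)$ vanishes in some finite unramified
  cover.
\end{fact}

We can now state the global half of the construction.

\begin{thm}[Closing up]\label{thm:closing}
  Let $\A$ be a rational, marked and colored arrangement with at least
  one vertex.  Suppose that $\orb(\cS)$ is aspherical for every closed
  subset $\cS$, and let $W$ be the universal cover of $\orb(\A)$.  Then
  there is a smooth projective surface $Y$ whose universal cover $N$ is
  contractible, contains $W$ as a closed subset and a smooth
  submanifold, and admits a retraction from $N \setminus
  \operatorname{int} W$ onto $\partial W$.
\end{thm}

\begin{proof}
  \emph{Step 1: A periodic arrangement.}  Write the lines of $\A$ as
  $v_j^\perp$ with $v_j \in \mathfrak{o}^3$.  After multiplying the
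  vectors of the outer lines by an integer, the outer vector at each
  triple point is an $\mathfrak{o}$-linear combination of the other two.
  Let
  \[ V_j = \{ w \in v_j + q\,\mathfrak{o}^3 \mid (w,w) = (v_j,v_j) \} \]
  and call $w^\perp$ a line of \emph{type} $j$ when $w \in V_j$.  These
  lines form a locally finite $\Gamma(q)$-invariant family that contains
  $\A$.

  Fix $R > 0$ and suppose that the lines of $w \in V_i$ and $w' \in V_j$
  are within distance $2R$.  Then $(w,w') - (v_i,v_j)$ lies in
  $q\,\mathfrak{o}$.  It is bounded in terms of $R$ at the first place
  and by the Cauchy-Schwarz inequality at the second.  Hence it is zero
  when $q$ is large.  If $i=j$, anisotropy then gives $w=w'$.  By
  anisotropy and Witt's theorem, the lines meeting any ball of radius
  $R$ thus form a set $g\cS$.  Here $\cS \subset \A$, and $g$ is a
  unitary map that sends each relevant $v_j$ to the vector of type $j$.

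  Choose $R_0$ so that the ball of radius $R_0$ about $o$ meets every
  line of $\A$ and contains every vertex.  Choose $R_1 > R_0$ so that,
  for every $\cS \subset \A$, the changes made in
  Proposition~\ref{prop:cone} take place inside the open ball of radius
  $R_1$ about $o$.  Take $R = 10R_1$.  Let $p$ be a vertex of the
  periodic family and let $g\cS$ be the set of lines within $R$ of $p$.
  All of the vertices of $g\cS$, including $p$, lie within $R_0$ of
  $g(o)$.  So the vertices of the family fall into finite clusters of
  diameter at most $2R_0$ that are more than $R$ apart.  Choose one pair
  $(g,\cS)$ for each cluster, $\Gamma(q)$-equivariantly, using $(1,\A)$
  for the cluster of $\A$.  The balls of radius $R_1$ about the points
  $g(o)$ are disjoint, and each meets only the lines of its own set
  $g\cS$.

  Each of these sets $\cS$ is closed.  Indeed, suppose that $v_i$ and
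  $v_j$ belong to $\cS$ and that $v_l = av_i + bv_j$ is the outer vector
  at their triple point.  Since $a,b \in \mathfrak{o}$, the vector
  $gv_l$ lies in $V_l$, and its line passes through a vertex of the
  cluster.

  \emph{Step 2: The surface.}  Lines of the same type are disjoint, so
  the lines of type $j$ project to a smooth totally geodesic divisor
  $D_j$.  By Fact~\ref{fact:st} there is a finite cover $X$ of
  $\Gamma(q) \backslash B$ in which all of the preimages, still called
  $D_j$, are null-homologous modulo $5$.  Hence there are classes
  $\varphi_j \in H^1(X \setminus D_j;\Z/5)$ that take the value $1$ on
  every meridian of $D_j$.  Blow up the triple points of $\bigcup D_j$.
  Let $Y$ be a component of the normal branched cover of the blow-up
  defined by $\sum \varphi_j \chi_j$, where $\chi_j$ is the color of the
  $j$-th line.  It is unbranched along the exceptional curves because
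  the three colors sum to zero.  It is smooth over the double points
  because the two colors are independent.  Being finite over a
  projective surface, $Y$ is a smooth projective surface.

  \emph{Step 3: The universal cover.}  Apply Proposition~\ref{prop:cone}
  at every cluster, and let $W_1,\ldots,W_n \subset Y$ be the components
  of the preimages of the balls $U$.  Each $W_i$ is a finite manifold
  cover of $\orb(\cS)$ for a closed set $\cS$, so its universal cover
  $\wt W_i$ is contractible.  Give the rest of $Y$ the pullback of the
  modified metric.  Then replace $W_i$ by the orbispace quotient of the
  cone on $\partial \wt W_i$ by $\pi_1(W_i)$.  The charts of the
  resulting orbispace are locally $\cat(0)$ and locally complete.  Away
  from the apexes this follows from Proposition~\ref{prop:cone}(2) and
  Fact~\ref{fact:branched}, and at the apexes it follows from
  Proposition~\ref{prop:cone}(3).  The groups act freely and discretely
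  away from the apexes and the orbit space is compact, so the associated
  groupoid of local isometries is Hausdorff and complete.  The
  Cartan-Hadamard theorem for such groupoids
  \cite[III.$\mathcal{G}$.2.15]{BrHa99} says that the orbispace is the
  quotient of a complete $\cat(0)$ space $Z$ by a group of isometries.

  Replace each cone in $Z$ equivariantly by the corresponding $\wt W_i$.
  The result is a covering space $N$ of $Y$.  There is a map $N \to Z$
  that sends a collar of each $\partial \wt W_i$ radially onto its cone
  and sends the rest of $\wt W_i$ to the apex.  Since $\wt W_i$ and the
  cone are both contractible, this is a weak homotopy equivalence.  Thus
  $N$ is contractible.  One of the $\wt W_i$ is $W$.  Mapping to $Z$ and
  following geodesics toward the apex of this cone until they reach
  radius $1$ gives the retraction.
\end{proof}

\section{The joint\label{sec:joint}}

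We now turn to the local half of the construction.  This section studies
five lines in the half-space $\re \xi > 0$ of $\C^2$, with coordinates
$(\xi,\zeta)$.

\begin{defn}[Joints]\label{def:joint}
  Let $0 < m_1 \leq m_2$ and $0 < m_3 \leq m_4$, and put $M = m_2+m_4$.
  The \emph{joint} with these slopes consists of the line $r = \{\xi =
  1\}$ and the lines
  \begin{align*}
    x &\colon\ \zeta = M - m_1(\xi-1), &
    s &\colon\ \zeta = -M - m_2(\xi-1), \\
    y &\colon\ \zeta = -M + m_3(\xi-1), &
    t &\colon\ \zeta = M + m_4(\xi-1).
  \end{align*}
  Its vertices in the half-space are the triple points $r \cap s \cap y$
  and $r \cap x \cap t$ and the double point $x \cap y$.  Every other
  intersection has $\xi \leq -1$.  The outer lines are $s$ and $t$.  See
  Figure~\ref{fig:joint}.

  For large real $\xi$ the four sloping lines meet the $\zeta$-plane in
  real points, in the order $s < x < 0 < y < t$.  We use $\zeta = 0$ as
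  basepoint.  The same four letters denote the counter-clockwise
  meridians whose tails lie in the upper half-plane.
\end{defn}

\begin{figure}
  \begin{tikzpicture}[xscale=1.1,yscale=.42]
    \fill[black!8] (0,-6) rectangle (4.5,6);
    \draw[dashed] (0,-6)--(0,6);
    \draw[thick] (1,-5)--(1,5) node[above] {$r$};
    \draw[thick] (-1.5,4.5)--(4.5,-1.5) node[right] {$x$};
    \draw[thick] (-1.5,-4.5)--(4.5,1.5) node[right] {$y$};
    \draw[thick] (-1.5,.5)--(4.5,-5.5) node[right] {$s$};
    \draw[thick] (-1.5,-.5)--(4.5,5.5) node[right] {$t$};
    \node at (1,2) {$\bullet$};
    \node at (1,-2) {$\bullet$};
    \node at (3,0) {$\bullet$};
  \end{tikzpicture}
  \caption{The real points of a joint.  The shaded half-space contains
    two triple points and one double point.\label{fig:joint}}
\end{figure}

When we pass to a subset of the lines, the meridian of a missing line is
understood to be trivial.

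\begin{prop}[Joints]\label{prop:joint}
  For every closed subset of a joint, the orbifold is aspherical and the
  free products $\langle s \rangle * \langle x \rangle$ and $\langle y
  \rangle * \langle t \rangle$ of the local groups inject into its
  fundamental group.  For the full joint,
  \[ s^{-1}x = y\,t^{-1}. \]
\end{prop}

\begin{proof}
  By Lemma~\ref{lem:convex} we can restrict $\xi$ to a thin neighborhood
  of a real interval and cut along a fiber with $\xi$ slightly larger
  than $1$.  In this fiber the lines occur in the order $s,y,x,t$.  The
  part with smaller $\xi$ is cut by $\re \zeta = 0$ into neighborhoods
  of the two points $(1,\mp M)$, which overlap in a neighborhood of a
  piece of $r$.  Call their groups $G_-$ and $G_+$.  Up to homotopy, the
  part with larger $\xi$ is obtained from the fiber by enlarging the
  wedge of the classifying spaces of $\langle x \rangle$ and $\langle y
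  \rangle$ to that of $Q = \langle x \rangle \times \langle y \rangle$.
  Moving the fiber past the double point conjugates one of $x$ and $y$
  by the other, so it does not change the four meridians.  Thus the
  orbifold is the union of aspherical spaces with groups $G_-$, $G_+$
  and $Q$.  They share a basepoint, and they are glued in pairs along
  $\langle r \rangle$, $\langle x \rangle$ and $\langle y \rangle$.

  A proper closed subset omits at least one of $r$, $x$ and $y$.  If it
  omits $r$, the union is the graph of spaces for $G_- *_{\langle y
  \rangle} Q *_{\langle x \rangle} G_+$.  If it omits $x$ or $y$, it is
  the graph of spaces for $G_- *_{\langle r \rangle} G_+$.  In both
  cases it is aspherical.  Distinct lines have trivially intersecting
  local groups in each of $G_-$, $G_+$ and $Q$, so the two free products
  inject by the normal form theorem for amalgams.

  For the full joint the two exceptional curves give the relations $syr
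  = 1$ and $xtr = 1$.  More precisely, the union is homotopy equivalent
  to the orbihedron with one vertex with group $Q$, three loops $s$, $t$
  and $r$, two $2$-cells for these relations, and a disc with a cone
  point of order $5$ attached to each loop.  Put $e = s^{-1}x$.  The
  relations give
  \[ s = xe^{-1}, \qquad t = e^{-1}y, \qquad r^{-1} = xe^{-1}y, \]
  and in particular $e = yt^{-1}$.  Cancelling the two $2$-cells leaves
  the vertex, one loop $e$, and three cone discs attached along
  $ge^{-1}$ for $g \in \{x,y,xy\}$.

  Sending $x$, $y$ and $e$ to a basis of $(\Z/5)^3$ defines a finite
  cover of this orbihedron that is an ordinary $2$-complex of pentagons.
  Make them regular right-angled hyperbolic pentagons.  The link of a
  vertex has two copies of $Q$ as its vertex set, and it has an edge
  from $a$ in the first copy to $ag$ in the second for each $g \in
  \{x,y,xy\}$.  This is a simple bipartite graph with edges of length
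  $\frac{\pi}{2}$.  So the complex is non-positively curved, and hence
  aspherical.

  The group $\langle s \rangle * \langle x \rangle$ is the fundamental
  group of the smaller orbihedron with vertex group $\langle x \rangle$,
  the loop $e$, and only the disc with $g = x$.  Its link is the full
  subgraph on the two copies of $\langle x \rangle$, because $y$ and
  $xy$ are not in $\langle x \rangle$.  A path that leaves this subgraph
  and returns to it without backtracking has length at least $\pi$.  The
  induced map of pentagon complexes is therefore a local isometry, and
  it is $\pi_1$-injective by \cite[II.4.14]{BrHa99}.  The same argument
  with $g = y$ applies to $\langle y \rangle * \langle t \rangle$.
\end{proof}

\section{Chains\label{sec:chains}}

In this section many small joints are strung together along an arc in
$\sph^3$.  All distances in this section and the next are euclidean or
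spherical.

\begin{defn}[Caps]
  The \emph{cap} with center $n \in \sph^3$ and radius $\rho <
  \frac{\pi}{2}$ is the set of $z \in \bar B$ with $\re \langle z,n
  \rangle \geq \cos\rho$, and its \emph{line} is $\langle z,n \rangle =
  \cos\rho$.  A \emph{Legendrian circle} is a unitary image of the real
  unit circle.  Two caps \emph{touch} when their centers lie on a
  Legendrian circle, at a distance equal to the sum of their radii.  In
  suitable unitary coordinates their centers are then
  $(\cos\rho,-\sin\rho)$ and $(\cos\rho',\sin\rho')$, and their only
  common point is $(1,0)$.  In the \emph{local coordinates} $\xi =
  1-z_1$ and $\zeta = z_2$ their lines are $\zeta = -\xi\cot\rho$ and
  $\zeta = \xi\cot\rho'$.
\end{defn}

Every chain starts and ends at the same four lines.

\begin{defn}[Routes]\label{def:route}
  Let $p(\vartheta) = (\cos\vartheta,\sin\vartheta)$ and let $\alpha_0$
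  be the arc $0 \leq \vartheta \leq \frac{\pi}{2}$, with midpoint $z_0$.
  The two \emph{inner end lines} join $p(0)$ to $p(-\frac{\pi}{2})$ and
  $p(\frac{\pi}{2})$ to $p(\pi)$.  They are the lines of two disjoint
  \emph{end caps}.  The two \emph{outer end lines} join $p(0)$ to
  $p(-\frac{\pi}{4})$ and $p(\frac{\pi}{2})$ to $p(\frac{3\pi}{4})$.
  Let $\cE$ be the union of these four lines.

  A \emph{route} is an embedded arc $\alpha \subset \sph^3$ made of
  finitely many arcs of Legendrian circles.  We require that it agrees
  with $\alpha_0$ near its endpoints and near $z_0$, that its interior
  misses $\cE$, and that it is homotopic to $\alpha_0$ in the complement
  of $\cE$, relative to neighborhoods of the endpoints.

  In a fiber near $p(0)$ with $\xi$ small and positive, call the inner
  and outer end lines $x$ and $s$, and let $e_- = s^{-1}x$ with the
  conventions of Definition~\ref{def:joint}.  Near $p(\frac{\pi}{2})$
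  call them $y$ and $t$, and let $e_+ = yt^{-1}$.  We connect these two
  loops to $\alpha$ by short segments outside the end caps.
\end{defn}

A route can be covered by a string of arbitrarily small caps
$P_1,\ldots,P_k$ in which each touches the next, and $P_1$ and $P_k$
touch the end caps.  To see this, put a small cap at each corner and
fill the remaining arcs with much smaller ones.  Then non-consecutive
caps are disjoint, and the string meets $\cE$ only at the endpoints of
$\alpha$.  Let $p_0,\ldots,p_k$ be the touching points in order.

\begin{defn}[Chains]
  At $p_i$ let $-m_1$ and $m_3$ be the slopes of the lines of the two
  touching caps.  Let $m_2 = m_1$ and $m_4 = m_3$, except that $-m_2$ at
  $p_0$ and $m_4$ at $p_k$ are the slopes of the outer end lines.  Put
  $M_i = m_2+m_4$.  For small $\epsilon > 0$ let $r_i$ be the line $\xi
  = \epsilon$ and mark the two points $(\epsilon,\pm M_i\epsilon)$ on
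  it.

  For $1 \leq i \leq k$ let $s_i$ be the line through the two marked
  points, one near $p_{i-1}$ and one near $p_i$, that lie on the side of
  $P_i$.  Let $x_i$ be the line through the other two.  Define $s_0$,
  $x_0$, $s_{k+1}$ and $x_{k+1}$ in the same way, using the far
  endpoints of the outer and inner end lines as their second points.
  The pair $\{x_i,s_i\}$ is the $i$-th \emph{cable}.  The \emph{chain}
  $\A$ consists of all of the lines $x_i$, $s_i$ and $r_i$, and its
  outer lines are the $s_i$.
\end{defn}

When the local coordinates at $p_i$ are divided by $\epsilon$, the ball
converges to the half-space $\re \xi > 0$ and the lines $r_i$, $s_i$,
$x_i$, $x_{i+1}$, $s_{i+1}$ converge to the lines $r$, $s$, $x$, $y$,
$t$ of a joint.  The two triple points are present for every $\epsilon$,
so the topology near $p_i$ is that of the joint.

\begin{lem}[Vertices and colors]\label{lem:vertices}
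  For small $\epsilon$ the chain is a marked arrangement, its only
  vertices are those of its joints, and it has a coloring.
\end{lem}

\begin{proof}
  Two lines that do not belong to a common joint stay apart in $\bar B$
  as $\epsilon \to 0$.  The rescaled limit accounts for all other pairs
  except $x_i$ and $s_i$ with $1 \leq i \leq k$, which become parallel.
  Let $n_i$ be the center of $P_i$, let $\lambda = \langle z,n_i
  \rangle$, and let $\omega$ be the orthogonal coordinate.  Both lines
  are graphs of $\lambda$ over $\omega$.  The difference $s_i - x_i$,
  divided by $\epsilon$, converges to a complex affine function
  $\delta(\omega)$.  At $p_{i-1}$ and $p_i$ this function has the
  positive values $2M_{i-1}\sin\rho_i$ and $2M_i\sin\rho_i$, where
  $\rho_i$ is the radius of $P_i$.  A zero of $\delta$ must lie on the
  real line through these two boundary points and outside the segment
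  between them.  So the two lines do not meet in $\bar B$.

  For the coloring, let $\mathbf{a}_0$, $\mathbf{a}_1$, $\mathbf{b}$ be
  a basis of $(\Z/5)^3$, read subscripts modulo $2$, and put
  \[ \chi(x_i) = \mathbf{a}_i, \qquad
     \chi(s_i) = \mathbf{a}_i - \mathbf{b}, \qquad
     \chi(r_i) = \mathbf{b} - \mathbf{a}_0 - \mathbf{a}_1. \]
  These five vectors are pairwise independent, and the colors sum to
  zero on the triples $\{r_i,s_i,x_{i+1}\}$ and $\{r_i,x_i,s_{i+1}\}$.
\end{proof}

The next proposition says that a chain carries a figure-eight loop from
one end of its route to the other.

\begin{prop}[Chains]\label{prop:chain}
  Let $\cN$ be a neighborhood of a route $\alpha$ in $\bar B$.  If the
  caps are small and then $\epsilon$ is small, the following hold.
  \begin{enumerate}
  \item The orbifold $\orb(\cS)$ is aspherical for every closed subset
    $\cS$ of the chain $\A$.
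  \item There is an open convex set $\Omega$, with $B \setminus \cN
    \subset \Omega \subset B$, that meets only the lines of the two end
    cables.
  \item There is an arc $\gamma \subset \Omega \cap \cN$, a small
    displacement of $\alpha$, along which $e_-$ and $e_+$ are equal in
    the fundamental group of the part of $\orb(\A)$ over $\cN$.  Their
    common value $e \in \pi_1\orb(\A)$ is non-trivial.
  \end{enumerate}
\end{prop}

\begin{proof}
  Write $\xi_i$ for the first local coordinate at $p_i$.  After fixing
  the caps, choose $\eta > 0$ small and put
  \[ B_i = B \cap \{\re \xi_i < 2\eta\}, \qquad
     B' = B \cap \{\re \xi_i > \eta \text{ for all } i\}. \]
  In the closure of $B'$ the caps $P_1,\ldots,P_k$ are disjoint from
  each other and from $\cE$.  Enlarge them slightly, keeping this
  property, and let $\Omega$ be the complement in $B'$ of the enlarged
  caps.  For small $\epsilon$ the $i$-th cable lies in the $i$-th
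  enlarged cap, the lines $r_i$ miss $B'$, and the disjoint sets $B_i$
  each meet only the five lines of one joint.  This gives (2).

  In the fiber $\xi_i = \frac32\eta$ take the real segment through
  $\zeta = 0$ between the flat faces of the adjacent enlarged caps.  At
  the two ends, stop at $\zeta = 0$.  Joining these by segments in the
  faces gives an arc $\gamma$, which we push slightly into $\Omega$.  We
  use $\gamma$ to connect all basepoints.

  Fix a closed set $\cS$ and let $F_i$ be the free product of the local
  groups of the lines of the $i$-th cable that belong to $\cS$.  By
  Lemma~\ref{lem:convex} the part of the $i$-th enlarged cap in $B'$
  gives a $K(F_i,1)$, and it is attached to $\Omega$ along a convex set
  that meets no line.  The orbifold over $\Omega$ is equivalent to the
  orbifold of the end cables in $B$.  We claim that this is the wedge of
  $K(F_0,1)$ and $K(F_{k+1},1)$ along $\gamma$.  For the route
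  $\alpha_0$ this is seen by cutting off the two end caps, and the claim
  depends only on the homotopy class of the route.  Thus the orbifold
  over $B'$ is the wedge of all of the $K(F_i,1)$ along $\gamma$, and
  $B' \cap B_i$ contributes the two summands $F_i$ and $F_{i+1}$.

  By Lemma~\ref{lem:convex} again, the orbifold over $B_i$ is that of a
  closed subset of a joint.  Its meridians agree with those in the fiber
  $\xi_i = \frac32\eta$, because the real parts of the four points keep
  their order as $\xi_i$ increases from a large multiple of $\epsilon$
  to $\frac32\eta$.  It follows that $\orb(\cS)$ is homotopy equivalent
  to the linear graph of spaces in which consecutive joints are glued
  along the spaces $K(F_i,1)$.  By Proposition~\ref{prop:joint} the
  vertex spaces are aspherical and the edge groups inject.  This proves
  (1).

  For (3) we compare the two ends of the $i$-th cable.  Slide a small
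  transverse disc from one end to the other, using the coordinate
  $\lambda$ of Lemma~\ref{lem:vertices}.  Since $\delta$ is positive on
  the chord from $p_{i-1}$ to $p_i$, the basepoint, $x_i$ and $s_i$ stay
  in this order from left to right.  Let $x$ be the meridian of $x_i$
  with a straight tail.  Let $s_\uparrow$ and $s_\downarrow$ be the
  meridians of $s_i$ whose tails pass above and below $x_i$ in the
  $\lambda$-plane.  The loop around both lines is $xs_\uparrow =
  s_\downarrow x$.  At $p_{i-1}$ the coordinate $\lambda$ increases with
  $\zeta$, so the element $yt^{-1}$ of that joint is
  $xs_\uparrow^{-1}$.  At $p_i$ the coordinate $\lambda$ increases with
  $-\zeta$, so the element $s^{-1}x$ of that joint is
  \[ s_\downarrow^{-1}x = (xs_\uparrow^{-1}x^{-1})\,x
     = xs_\uparrow^{-1}. \]
  These agree.  Applying Proposition~\ref{prop:joint} at each joint now
  shows that $e_- = e_+$.  The homotopies take place in the sets $B_i$
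  and near the enlarged caps, all of which lie in $\cN$.  Finally, $e_-$
  is a non-trivial element of $F_0$, and $F_0$ injects into
  $\pi_1\orb(\A)$.
\end{proof}

\section{A knotted route\label{sec:knot}}

This section chooses the route so that the universal cover of the
orbifold of the chain contains a splice pair.

\begin{defn}[A punctured torus]
  Intersect $\bar B$ with a small round ball about $z_0$ and with the
  real hyperplane through $z_0$ perpendicular to $\alpha_0$.  The result
  is a convex $3$-ball $H$.  Its boundary is the union of a disc $D
  \subset \sph^3$ and a disc $\Delta$ whose interior lies in $B$.  Let
  $D' \subset \sph^3$ be a slightly larger concentric disc and let $c =
  \partial D'$.

  Base the loops $e_\pm$ at $z_0$ by means of $\alpha_0$.  They can be
  homotoped into $\sph^3$ in the complement of $\cE$, because a flat
  $3$-ball cutting off an endpoint of $\alpha_0$ meets $\cE$ in a
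  trivial tangle.  So there is a simple closed curve $\nu$ in $\sph^3
  \setminus (\cE \cup \alpha_0)$ that meets $D'$ only at one point of
  $c$, runs parallel to $\alpha_0$ there, and represents
  \[ (e_- e_+^{-1})^2 \in \pi_1(\bar B \setminus \cE, z_0) \]
  when joined to $z_0$ through $D'$.  Let $S_0$ be the union of a thin
  annulus about $c$, transverse to $D'$, and a thin orientable band
  along $\nu$.  This is a genus one surface with one boundary component,
  and we orient it so that $c^+ = \partial D$.
\end{defn}

We now tie a knot in the strands of $\alpha_0$ that pass through
$\partial S_0$.

\begin{defn}[The knotted route]\label{def:knotted}
  Compressing $S_0$ along $D'$ gives a disc bounded by $\partial S_0$.
  A regular neighborhood $C$ of this disc is a $3$-ball disjoint from
  $\cE \cup D'$.  Remove a thin tubular neighborhood of $\partial S_0$
  from $C$ and glue in the exterior $E$ of a non-trivial knot,
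  exchanging meridian and longitude.  Since $\partial S_0$ is unknotted
  in $C$, the result is again a $3$-ball, and we identify it with $C$
  relative to the boundary.  This carries $\alpha_0$ to a new arc
  $\alpha_1$.  It carries $S_0$, trimmed slightly, to a surface $S$
  whose boundary is a meridian of $E$.  We keep the names $c$ and $\nu$
  for the curves on $S$.  Everything happens inside a ball that misses
  $\cE$, so no homotopy class of paths in the complement of $\cE$ has
  changed.

  Nearby points of $\sph^3$ can be joined by short paths made of arcs of
  Legendrian circles, since these are the horizontal lifts of geodesic
  polygons under the Hopf fibration.  Approximate $\alpha_1$ uniformly
  by such a path, keeping it fixed near its endpoints and near $z_0$,
  and erase any small loops.  The result is a route $\alpha$ that misses
  $E \cup S$ and meets $H \cup D'$ only at $z_0$.
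\end{defn}

The identity $e_- = e_+$ shows up as a linking number in the universal
cover.

\begin{prop}[A splice pair]\label{prop:splice}
  Let $\A$ be a chain as in Proposition~\ref{prop:chain}, for the route
  of Definition~\ref{def:knotted} and a sufficiently thin neighborhood
  $\cN$.  Let $W$ be the universal cover of $\orb(\A)$.  Then $(E,S)$
  lifts to a splice pair in $\partial W$.
\end{prop}

\begin{proof}
  By Lemma~\ref{lem:vertices} and Proposition~\ref{prop:chain}(1), $W$
  is a contractible manifold.  Take $\cN$ to miss $E$, $S$, $\Delta$ and
  $D' \setminus D$.  By Lemma~\ref{lem:convex} and the choice of $\nu$,
  there is a homotopy in $\Omega$, avoiding the lines, from $\nu$ to the
  loop $\nu_1 = (e_-e_+^{-1})^2$ formed along $\gamma$.  During this
  homotopy the basepoint moves along a short path near $z_0$.  By
  Proposition~\ref{prop:chain}(3), $\nu_1$ is null-homotopic in the part
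  of $\orb(\A)$ over $\cN$.  The curve $c$ is null-homotopic because
  $\Delta$ meets no line.  Thus $\pi_1(S)$ has trivial image in
  $\pi_1\orb(\A)$.  So does $\pi_1(E)$, since it is normally generated
  by $\partial S$.  Hence $E \cup S$ lifts to $\partial W$.

  Fix a lift and keep the same names for the lifted objects.  The curve
  $c^+$ bounds a lift of $\Delta$, and $c$ bounds a disjoint parallel
  disc.  So $\lk(c^+,c) = 0$.  The curve $\nu$ bounds the lifted
  homotopy from $\nu$ to $\nu_1$ together with a null-homotopy of
  $\nu_1$ over $\cN$, and the latter misses $\Delta$.  The convex set $H
  \cap \Omega$ meets no line, so it lifts to a hypersurface in the
  preimage of $\Omega$ whose boundary is our lift of $\Delta$.  Since
  $\nu$ misses $H$, the number $\lk(c^+,\nu)$ is, up to sign, the
  algebraic number of times that $\nu_1$ crosses this hypersurface.

  The lift of $e_-e_+^{-1}$ runs along two lifts of $\gamma$ in opposite
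  directions.  One of them crosses our lift of $H \cap \Omega$
  algebraically once.  The other is its translate by $e$, and it crosses
  a different lift because $e \neq 1$.  Since $\nu_1$ traverses this
  loop twice, $\lk(c^+,\nu) = \pm 2$.  The curves $c^+$ and $c^-$ differ
  by a meridian of $\nu$, so $\lk(\nu^+,c) = \lk(\nu,c^-)$ is odd.  The
  Seifert matrix has a zero on the diagonal and two non-zero entries off
  the diagonal.  It is therefore non-degenerate.
\end{proof}

\section{Proofs of Main Theorems\label{sec:theorems}}

It remains to combine the local and global halves of the construction.

\renewcommand{\themain}{\ref{main:exotic}}
\begin{main}[Exotic universal cover]
  There is a smooth complex projective surface $Y$ whose universal
  cover is contractible but is not simply connected at infinity.  In
  particular, $Y$ is aspherical and its universal cover is not
  homeomorphic to $\R^4$.
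\end{main}

\begin{proof}
  Let $\A$ be the chain of Proposition~\ref{prop:splice}.  Each of its
  lines is determined by two points, which are marked points or far
  endpoints of end lines.  Move all of these points slightly to rational
  points.  The triple points persist, no vertex is created or destroyed,
  and the lines stay transverse to $\sph^3$.  Hence the orbifolds of
  $\A$ and its subsets do not change up to diffeomorphism, and we may
  assume that $\A$ is rational.  By Lemma~\ref{lem:vertices} and
  Proposition~\ref{prop:chain}(1) it satisfies the hypotheses of
  Theorem~\ref{thm:closing}.  That theorem gives a smooth projective
  surface $Y$ with contractible universal cover $N \supset W$ and a
  retraction of $N \setminus \operatorname{int} W$ onto $\partial W$.
  By Proposition~\ref{prop:splice} there is a splice pair in $\partial
  W$, so by Proposition~\ref{prop:end} the manifold $N$ is not simply
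  connected at infinity.
\end{proof}

The second theorem follows from the first and from the map to the ball
quotient.

\renewcommand{\themain}{\ref{main:einstein}}
\begin{main}[Einstein metric]
  The surface $Y$ is Kobayashi hyperbolic and it has a
  K\"ahler-Einstein metric of negative Ricci curvature.  Nevertheless,
  no closed manifold homotopy equivalent to $Y$ is covered by $\R^4$ or
  has a locally $\cat(0)$ metric.
\end{main}

\begin{proof}
  An entire curve in $Y$ has constant image in the ball quotient $X$.
  The curves contracted by $Y \to X$ are smooth, disjoint, and cover the
  hyperbolic sphere with three cone points of order $5$.  So the entire
  curve is constant, and $Y$ is Kobayashi hyperbolic by Brody's theorem.
  Since $Y$ dominates $X$ it is of general type, and since it contains
  no rational curve its canonical bundle is ample.  The theorem of Aubin
  and Yau now provides the K\"ahler-Einstein metric.

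  A homotopy equivalence from $Y$ to a closed manifold lifts to a proper
  homotopy equivalence of universal covers, and this preserves simple
  connectivity at infinity.  The other manifold is therefore a
  $4$-manifold that is not covered by $\R^4$.  It has no locally
  $\cat(0)$ metric because every $\cat(0)$ topological $4$-manifold is
  homeomorphic to $\R^4$ \cite{LyNaSt24}.
\end{proof}

\begin{rem}[Remaining questions]
  We have not determined whether the universal cover of $Y$ is Stein, as
  the conjecture of \cite{LiMaWa21} predicts, or whether $\pi_1(Y)$ is
  word hyperbolic.
\end{rem}

\end{document}
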